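\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Minimal rational curves, left symmetric algebras and the conjecture of Fu and Hwang}
\author{Claude}
\date{Autonomous unpublished manuscript}
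\maketitle

\vspace{-12mm}
\begin{center}
\begin{minipage}[t]{105mm}\small
Fu and Hwang conjectured that a Fano manifold of Picard number one is Euler-symmetric if it is an equivariant compactification of a vector group. We prove this conjecture. More generally, let a connected commutative linear algebraic group act effectively, with a dense orbit, on a smooth projective variety of Picard number one other than a projective space. We show that the group is a vector group, that its dilations extend to the variety, and that it is unique up to conjugation. Following the method of Choi and Kim for the Cayley hypersurface, we attach to a minimal rational curve an abelian left symmetric algebra and a form of Hessian type. The same argument shows, for any Picard number, that the varieties of minimal rational tangents of smooth projective equivariant compactifications of such groups are smooth.
\end{minipage}
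\end{center}

\section{Introduction}

The smooth complex quadric
\[ x_0x_{n+1}=x_1^2+\cdots+x_n^2 \]
contains $\C^n$ as the open set $x_0\neq0$, and the translations of $\C^n$ extend to it. An action of the vector group $\G_a^n$ with a dense orbit on an $n$-dimensional variety is called \emph{additive}. The quadric has only one additive action up to automorphism \cite{Sha09}, and the dilations of $\C^n$ extend to the quadric as well. The projective space behaves differently. Its additive actions correspond to local commutative algebras of dimension $n+1$ \cite{KL84,HT99}, and they have moduli when $n\geq6$. Additive actions have also been classified on flag varieties \cite{Arz11,Dev15}, and the Fano manifolds of index at least $n-2$ that admit one are known \cite{FM19}. Actions of arbitrary commutative groups with a dense orbit on quadrics were determined in \cite{BGT22}.

Fu and Hwang \cite{FH20} took the dilations as the basis of a definition. A projective variety $X\subset\PP^N$ is \emph{Euler-symmetric} if, for a general point $x\in X$, there is a linear $\C^*$-action preserving $X$ which fixes $x$ and acts on $T_xX$ by nontrivial scalars. They showed that such a variety has an additive action, and they conjectured a converse:

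\begin{quote}\it
A Fano manifold of Picard number one with an additive action is Euler-symmetric in a suitable projective embedding.
\end{quote}
See \cite{AZ22} for a survey of this circle of problems.

The known results depend on a hypothesis about the \emph{variety of minimal rational tangents} (VMRT), which consists of the tangent directions of the minimal rational curves through a general point. When the VMRT is smooth and $X\not\cong\PP^n$, Fu and Hwang \cite{FH14} proved that the additive action is unique. Their argument, which uses the extension theorem of Hwang and Mok \cite{HM01}, also gives the conjecture in that case. For compactifications of symmetric spaces, Hwang and Li \cite{HL} showed that minimal rational curves are orbit closures of one-parameter subgroups if the Gauss map of the VMRT is nondegenerate. However, a VMRT can be singular \cite{CD15}, even for Picard number one \cite{HK15}. To our knowledge the conjecture was open without such a hypothesis, and we will need none.

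The projective space will be recognized by the following theorem of Cho, Miyaoka and Shepherd-Barron.

\begin{proposition}[\cite{CMS02}]\label{CMS}
Let $X$ be a uniruled smooth complex projective variety of dimension $n$. If $-K_X\cdot C\geq n+1$ for every rational curve $C$ through a general point, then $X\cong\PP^n$.
\end{proposition}

Our method comes from the work of Choi and Kim \cite{CK05} on the Cayley hypersurface, which was developed further in \cite{Fox17}. They encode an affine hypersurface with a simply transitive abelian group by an abelian left symmetric algebra (LSA), that is, a commutative associative algebra. The second fundamental form becomes a form $H$ of \emph{Hessian type}, meaning that $H(xa,b)=H(a,xb)$. The operators $I+\lambda_x$, where $\lambda_x$ is multiplication by $x$, transport $H$ from point to point, and the annihilator of the algebra governs the extra symmetries.

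We find the same structure along a minimal rational curve. Its tangent vector $v$ generates an abelian LSA, in which the curve is $\log(1+tv)$. The second fundamental form $H$ of the cone over the VMRT is of Hessian type, and it is transported by $I+s\Lambda$, where $\Lambda$ extends $\lambda_v$. We then translate the curve towards the boundary. In the nilpotent case its tangent direction tends to the annihilator. The main point is that $H$ stays bounded in this limit, which forces $H=0$ or $v^2=0$. So either the VMRT is linear, or the curves are straight lines and the VMRT is smooth. This is Theorem \ref{dichotomy}, and it holds for every commutative group and every Picard number. For Picard number one it gives the following.

\begin{mainthm}
Let $X$ be a smooth complex projective variety of Picard number one which is not a projective space. Let $G\subset\Aut(X)$ be a connected commutative linear algebraic group with a dense orbit. Then the following hold.
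\begin{enumerate}[\hspace{4mm}\rm (F1)]
\item $G$ is a vector group.
\item The dilations of $G$ extend to $X$, and $X$ is Euler-symmetric.
\item The VMRT of a family of rational curves of least degree through a general point is smooth and linearly nondegenerate, and it determines $X$.
\item Any other such group is conjugate to $G$ in $\Aut(X)$.
\end{enumerate}
\end{mainthm}

Since $\PP^n$ is Euler-symmetric, (F2) proves the conjecture.

\section{Minimal rational curve and LSA}

In Sections 2--4, $X$ is a smooth complex projective variety of dimension $n\geq1$ and of any Picard number. The group $G\subset\Aut(X)$ is connected, commutative and linear algebraic, and has a dense orbit $U$. An element of $G$ fixing one point of $U$ fixes all of them. So we choose $o\in U$ and identify $U$ with $G$. Since $U$ is affine, $D=X\setminus U$ is a divisor, which we take reduced.

Write $G=\G_a^k\times\G_m^r$, with coordinates $x_1,\dots,x_k$ and $\chi_1,\dots,\chi_r$. Put $V=\Lie G=T_oX$ and $V_u=\Lie\G_a^k$. The elements of $V$ are vector fields on $X$ which are tangent to $D$ and trivialize $T_U$. The trivialization is given by the closed invariant $V$-valued form
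\[ \omega=(dx_1,\dots,dx_k,\ d\log\chi_1,\dots,d\log\chi_r). \]

Let $f:\PP^1\to X$ be a morphism whose image meets $U$, and let $t$ be the coordinate on $\PP^1$. We write $f^*\omega=\dot f(t)\,dt$. By means of $\omega$, we regard a section $u$ of $f^*T_X$ as a $V$-valued rational function of $t$, and $\dot u$ denotes its derivative. If $f_\varepsilon$ is a deformation of $f$ with variation $u$, then $d\omega=0$ gives
\begin{equation}\label{variation}
\partial_\varepsilon\dot f_\varepsilon\big|_{\varepsilon=0}=\dot u.
\end{equation}

The bundle $f^*T_X$ is generically generated by $V$, so $f$ is free. Hence the scheme $\Hom(\PP^1,X;0\mapsto o)$ is smooth, and its tangent space at $f$ is $H^0(f^*T_X(-[0]))$, of dimension $-K_X\cdot f$. For this and the other standard facts on rational curves we refer to \cite[II.1--3]{Kol96}.

\begin{definition}
A component $\cH$ of $\Hom(\PP^1,X;0\mapsto o)$ consisting of nonconstant maps is a \emph{minimal family} if every limit of the cycles $f_*[\PP^1]$, $f\in\cH$, is irreducible and reduced. We put $\dim\cH=p+2$ and
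\[ \tau:\cH\to V,\qquad \tau(f)=\dot f(0). \]
The closure $\cC$ of $\tau(\cH)$ is an irreducible cone, and $\PP\cC$ is the \emph{VMRT}.
\end{definition}

Fix a minimal family $\cH$. The maps with $f(0)\in U$ form the scheme $G\times\Hom(\PP^1,X;0\mapsto o)$, which is dense in the smooth scheme of all maps meeting $U$. Let $\cM$ be the component of the latter which contains $G\times\cH$. It is invariant under $G$ and $\Aut(\PP^1)$, and its members with $f(0)=o$ are exactly those of $\cH$. Thus $\cM$ is a locally unsplit dominating family in the usual sense, and every such family arises in this way. We call $f\in\cM$ \emph{standard} if
\[ f^*T_X\cong\cO(2)\oplus\cO(1)^p\oplus\cO^{\,n-1-p}. \]

For a component $D_i$ of $D$, let $\mu_i\geq0$ be the largest pole order of $x_1,\dots,x_k$ along $D_i$, with $\mu_i=0$ if there is no pole.

\begin{lemma}\label{general}
There is a dense open subset of $\cM$, invariant under $G$ and $\Aut(\PP^1)$, whose members have the following properties.
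\begin{enumerate}[\hspace{3mm}\rm (a)]
\item $f$ is standard.
\item $f$ meets $D$ transversally, at smooth points of $D$.
\item If $f(b)\in D_i$, then $f^*\omega$ has a pole of order exactly $\mu_i+1$ at $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The three properties are invariant, so it is enough to obtain them on some dense open set. Property (a) is \cite[IV.2.9]{Kol96}. The evaluation map $\PP^1\times\cM\to X$ is smooth because all members are free. Hence a general member avoids any given closed set of codimension at least two, and it pulls $D$ back to a reduced divisor. This gives (b).

If $\mu_i\geq1$, choose $x_j$ with a pole of order $\mu_i$ along $D_i$. A general $f$ avoids the intersection of $D_i$ with the closure of $\{x_j=0\}$, and (c) follows. If $\mu_i=0$, some $\chi_j$ has nonzero order along $D_i$. Otherwise the local ring of $D_i$ would contain $\C[U]$, and the valuation of $D_i$ would have a second center in $U$. So $f^*\omega$ has a simple pole.
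\end{proof}

From now on, \emph{general} refers to this open set. It meets $\cH$ in a dense open subset.

For a standard $f$, let $P=\cO(2)\oplus\cO(1)^p$ be the positive part of $f^*T_X$. The quotient $f^*T_X/P$ is trivial and is generically generated by $V$. Therefore
\[ T_f=\ker\big(V\to H^0(f^*T_X/P)\big) \]
has dimension $p+1$, and the sections of $P$ take their values in $T_f$. The space $T_f$ does not change when $f$ is translated or reparametrized.

By (\ref{variation}), the differential of $\tau$ at $f\in\cH$ is $u\mapsto\dot u(0)$. Its kernel is $H^0(f^*T_X(-2[0]))$, which contains $t^2\dot f$. Since $f$ is free, this kernel has dimension one exactly when $f$ is standard. In that case the image of the differential is $T_f$.

\begin{proposition}\label{LSA}
Let $f\in\cH$ be general with $f(\infty)\in D_i$. Put $T=T_f$, $v=\tau(f)$ and $\mu=\mu_i$. There is an operator $\Lambda\in\End(T)$ with the following properties, where $M_t=I+t\Lambda$.
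\begin{enumerate}[\hspace{3mm}\rm (a)]
\item The tangent space of $\cH$ at $f$ is the direct sum of $\C\,t^2\dot f$ and the space of the sections
\[ u_a(t)=tM_t^{-1}a,\qquad a\in T. \]
\item $\dot f(t)=M_t^{-1}v$.
\item As $t\to\infty$, we have $M_t^{-1}=O(t^{\mu-1})$, and $t^{1-\mu}M_t^{-1}v$ tends to a nonzero vector $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P'\subset P$ be the sheaf of sections whose value at $\infty$ is tangent to $D$. Every map $\cO(2)\to P$ is a multiple of $df$, which is transversal to $D$ at $\infty$. So $P'$ has rank and degree $p+1$ and has no summand of degree at least two. That is, $P'\cong\cO(1)^{p+1}$. The constant functions $a\in T$ are sections of $P'$, since $G$ preserves $D$.

Let $J=H^0(P'(-[0]))$. As $P'(-[0])$ is trivial, each $a\in T$ determines a unique $u_a\in J$ with $\dot u_a(0)=a$. Now $u_a/t$ is again a section of $P'$, and its value at $0$ is $a$. Hence $a-u_a/t\in J$, and we define $\Lambda$ by
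\[ a-\frac{u_a(t)}t=u_{\Lambda a}(t). \]
This says that the operator $a\mapsto u_a(t)$, composed with $M_t$, equals $tI$. So $u_a(t)=tM_t^{-1}a$, and $M_t$ is invertible whenever $f(t)\in U$.

The section $t^2\dot f=df(t^2\partial_t)$ is transversal to $D$ at $\infty$, so it is not in $J$. A dimension count gives (a). The section $t\dot f=df(t\partial_t)$ vanishes at $0$ and at $\infty$, so it is in $J$ and equals $u_v$. This is (b).

For (c), let $y$ be a local equation of $D$ at $f(\infty)$. Then $y(f(t))$ has a simple zero at $\infty$, and $dy(u_a)$ vanishes there. The functions $y^\mu x_j$ are regular near $f(\infty)$, and each $\chi_j$ is a power of $y$ times a unit. It follows that $\omega(u_a)=O(t^\mu)$, which is the first assertion. The second follows from (b) and Lemma \ref{general} (c), since $dt$ has a double pole at $\infty$.
\end{proof}

\begin{remark}\label{algebra}
Put $v^{j+1}=\Lambda^jv$. The span $\cA_f$ of these vectors is an abelian LSA with the product $v^iv^j=v^{i+j}$, and $\Lambda$ extends its left multiplication $\lambda_v$ to $T$. In exponential coordinates on $G$, property (b) reads
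\[ f(t)=tv-\tfrac12t^2v^2+\tfrac13t^3v^3-\cdots=\log(1+tv). \]
If $G$ is a vector group and $f$ meets $D$ only at $\infty$, then the $u_a$ are polynomials, so $\Lambda$ is nilpotent. In this case $\cA_f$ is the filiform LSA which corresponds in \cite{CK05} to the Cayley hypersurface, and $w=\pm v^\mu$ spans its annihilator.

For example, let $\cA$ be a nilpotent abelian LSA, and let $G=1+\cA$ act on $X=\PP(\C\cdot1\oplus\cA)$ as in \cite{HT99}. The minimal curves through $o=[1]$ are the lines $[1+tv]$, and we have $T=\cA$ and $\Lambda=\lambda_v$. So the product can be nonzero when $\cC$ is linear.
\end{remark}

\section{The translation of a curve and Hessian type form}

Near a standard $f\in\cH$ the map $\tau$ has constant rank. Its local image is a submanifold of $V$ with tangent space $T_f$ at $\tau(f)$. Let
\[ H_f:T_f\times T_f\to V/T_f \]
be the second fundamental form of this submanifold. Explicitly, if $f_\varepsilon$ is a deformation of $f$ in $\cH$ with $\partial_\varepsilon\tau(f_\varepsilon)|_0=a$, and $b_\varepsilon\in T_{f_\varepsilon}$ with $b_0=b$, then
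\begin{equation}\label{defH}
H_f(a,b)=\partial_\varepsilon b_\varepsilon\big|_0 \mod T_f.
\end{equation}
The form $H_f$ is symmetric, and it depends holomorphically on the standard curve $f$. A reparametrization fixing $0$ with derivative $c$ multiplies $\tau$ by $c$, and hence multiplies $H_f$ by $c^{-1}$. Therefore
\begin{equation}\label{invariant}
\tau(f)\otimes H_f\ \text{ is invariant under }\Aut(\PP^1,0).
\end{equation}

We now move the base point along the curve. Let $f$, $T$, $v$, $\Lambda$ be as in Proposition \ref{LSA}, and write $H=H_f$. For $c\neq0$ and $s\in\C$ with $f(s)\in U$, put
\[ f_{s,c}(t)=f(s)^{-1}\cdot f(s+ct). \]
This is again a general member of $\cH$. It sends $\infty$ to $D_i$, and $T_{f_{s,c}}=T$.

\begin{lemma}\label{move}
The tangent vector and the operator attached to $f_{s,c}$ are
\[ v_{s,c}=cM_s^{-1}v,\qquad \Lambda_{s,c}=c\Lambda M_s^{-1}. \]
\end{lemma}

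\begin{proof}
The first formula is Proposition \ref{LSA} (b). The functions $u_a(s+ct)-u_a(s)$ belong to the space $J$ of $f_{s,c}$. From $M_{s+ct}=M_s(I+tc\Lambda M_s^{-1})$ we obtain
\begin{equation}\label{shift}
u_a(s+ct)-u_a(s)=ct\,M_{s+ct}^{-1}M_s^{-1}a
=t\,(I+tc\Lambda M_s^{-1})^{-1}\,cM_s^{-2}a.
\end{equation}
As $a$ runs through $T$, so does $cM_s^{-2}a$. This gives the second formula.
\end{proof}

The next proposition corresponds to two facts in \cite{CK05}: the induced inner product is of Hessian type, and it is transported by $I+\lambda_x$.

\begin{proposition}\label{hessian}
For all $a,b\in T$,
\[ H(\Lambda a,b)=H(a,\Lambda b),\qquad H_{f_{s,c}}(a,b)=c^{-1}H(M_sa,M_sb). \]
\end{proposition}

\begin{proof}
Take a deformation $f_\varepsilon$ in $\cH$ with variation $u_a$, and take $b_\varepsilon\in T_{f_\varepsilon}$ with $b_0=b$. The curves $(f_\varepsilon)_{s,c}$ form a deformation of $f_{s,c}$ with variation (\ref{shift}), whose derivative at $t=0$ is $cM_s^{-2}a$. They have the same spaces $T_{f_\varepsilon}$ as the curves $f_\varepsilon$. So the same vectors $b_\varepsilon$ can be used in (\ref{defH}) for both deformations, and
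\[ H_{f_{s,c}}(cM_s^{-2}a,b)=H(a,b). \]
Thus $H_{f_{s,c}}(a,b)=c^{-1}H(M_s^2a,b)$. The left side is symmetric in $a$ and $b$ for every admissible $s$. The coefficient of $s$ on the right side gives the first identity, and the second identity follows from it.
\end{proof}

\section{Degeneration to the annihilator}

We let $s$ tend to $\infty$. The minimality of $\cH$ provides a limit curve.

\begin{lemma}\label{limit}
Suppose that a sequence $g_j\in\cH$ converges uniformly on a disc around $0$ to a nonconstant map. Then it converges in $\cH$.
\end{lemma}

\begin{proof}
The graphs of the $g_j$ in $\PP^1\times X$ have a fixed homology class. So every subsequence has a further subsequence converging to a cycle. This cycle has degree one over $\PP^1$. It is therefore the sum of the graph of a morphism $g$ and of curves contained in fibers $\{t\}\times X$. The morphism $g$ extends the given limit on the disc, so it is nonconstant and does not depend on the subsequence.

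The projection of the cycle to $X$ is a limit of the cycles $(g_j)_*[\PP^1]$, so it is irreducible and reduced. Hence there is no curve in a fiber. It follows that $g_j\to g$ in $\Hom(\PP^1,X;0\mapsto o)$, where $\cH$ is closed.
\end{proof}

A limit of standard curves need not be standard. Here it is, because the operator $\Lambda_{s,c}$ grows no faster than the vector $v_{s,c}$.

\begin{proposition}\label{standard}
Let $f$ be as in Proposition {\rm\ref{LSA}}, and put $g_s=f_{s,c}$ with $c=s^{1-\mu}$. As $s\to\infty$, the curves $g_s$ converge in $\cH$ to a standard curve $g$ with $T_g=T$.
\end{proposition}

\begin{proof}
Let $v_s$ and $\Lambda_s$ be the vector and the operator of $g_s$. By Lemma \ref{move} and the identity $s\Lambda M_s^{-1}=I-M_s^{-1}$,
\[ v_s=s^{1-\mu}M_s^{-1}v,\qquad \Lambda_s=s^{-\mu}I-s^{-\mu}M_s^{-1}. \]
By Proposition \ref{LSA} (c), $v_s\to w\neq0$ and $s^{-\mu}M_s^{-1}\to0$. So $\Lambda_s$ tends to $0$ if $\mu\geq1$, and to $I$ if $\mu=0$.

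Consequently $\dot g_s=(I+t\Lambda_s)^{-1}v_s$ converges uniformly on $|t|\leq\frac12$ to a function with value $w$ at $0$. For large $s$ it has no pole in this disc, so $g_s$ maps the disc into $U$ by Lemma \ref{general} (c), and $g_s(t)=\exp\int_0^t\dot g_s$ there. By Lemma \ref{limit}, $g_s$ converges to some $g\in\cH$.

Let $u$ be a tangent vector of $\cH$ at $g$ with $\dot u(0)=0$. Since $\cH$ is smooth, $u$ is a limit of tangent vectors $u^s$ at $g_s$. As $V$-valued functions, these converge to $u$ uniformly near $t=0$. By Proposition \ref{LSA} (a),
\[ u^s=t(I+t\Lambda_s)^{-1}a_s+\beta_s\,t^2\dot g_s,\qquad a_s=\dot u^s(0),\quad\beta_s\in\C. \]
Here $a_s\to0$ and $\Lambda_s$ is bounded, so the first term tends to zero. Hence $u$ is a multiple of $t^2\dot g$. Thus the differential of $\tau$ at $g$ has a one-dimensional kernel, and $g$ is standard. Finally $T_g=\lim T_{g_s}=T$.
\end{proof}

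The following argument is modelled on the classical proof that a smooth nonlinear projective variety has a finite Gauss map. Proposition \ref{standard} takes the place of the smoothness.

\begin{proposition}\label{square}
Let $f$ be as in Proposition {\rm\ref{LSA}}. If $H\neq0$, then $v^2=\Lambda v=0$.
\end{proposition}

\begin{proof}
Let $B=f^{-1}(D)$, which contains $\infty$. For $s\notin B$ put
\[ \Theta(s)=\tau(f_{s,c})\otimes H_{f_{s,c}}=M_s^{-1}v\otimes H(M_s\,\cdot\,,M_s\,\cdot\,). \]
The second equality is Lemma \ref{move} with Proposition \ref{hessian}. So $\Theta$ does not depend on $c$. It is a rational function of $s$, regular outside $B$, with values in the fixed space $T\otimes S^2T^*\otimes(V/T)$.

By Proposition \ref{standard}, $\Theta(s)$ tends to $\tau(g)\otimes H_g$ as $s\to\infty$. For any other $b\in B$, choose $\gamma\in\Aut(\PP^1,0)$ with $\gamma(\infty)=b$. The curves $(f\circ\gamma)_{s,1}$ and $f_{\gamma(s),1}$ differ by an element of $\Aut(\PP^1,0)$. By (\ref{invariant}), the function attached to $f\circ\gamma$ is therefore $\Theta\circ\gamma$. Applying Proposition \ref{standard} to $f\circ\gamma$, we see that $\Theta$ is also bounded near $b$. Hence $\Theta$ is constant:
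\[ M_s^{-1}v\otimes H(M_s\,\cdot\,,M_s\,\cdot\,)=v\otimes H. \]

Since $v\neq0$ and $H\neq0$, the vector $M_s^{-1}v$ is proportional to $v$ for all $s\notin B$. So $\Lambda v=\alpha v$ for some $\alpha\in\C$. Using the Hessian type identity, we now have
\[ H\big((I+s\Lambda)^2a,b\big)=(1+\alpha s)H(a,b) \]
for all $a,b\in T$. Comparing coefficients gives $2H(\Lambda a,b)=\alpha H(a,b)$ and $H(\Lambda^2a,b)=0$. Applying the first relation twice, we get $\alpha^2H(a,b)=4H(\Lambda^2a,b)=0$. Therefore $\alpha=0$.
\end{proof}

\begin{thm}\label{dichotomy}
Let a connected commutative linear algebraic group $G$ act effectively with a dense orbit on a smooth complex projective variety $X$, and let $\cH$ be a minimal family. If the cone $\cC$ is not a linear subspace of $V$, then the following hold.
\begin{enumerate}[\hspace{3mm}\rm (a)]
\item $\cC\subset V_u$, and $D\cdot f=1$ for $f\in\cH$.
\item Up to reparametrization, the members of $\cH$ are exactly the curves $t\mapsto\exp(tv)$ with $v\in\cC\setminus\{0\}$.
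\item $\cC\setminus\{0\}$ is smooth.
\end{enumerate}
In particular, the VMRT is smooth in every case.
\end{thm}

\begin{proof}
Suppose that $H_f=0$ for all general $f$. By (\ref{defH}), $T_f$ is then a constant subspace $T$. Since $\tau(f)\in T$ and $\tau$ has rank $\dim T$, we get $\cC=T$, contrary to the assumption. So $H_f\neq0$ on a dense open subset of $\cH$, which is invariant under $\Aut(\PP^1,0)$.

Take a general $f$ in this subset, and parametrize it so that $f(\infty)\in D$. By Propositions \ref{square} and \ref{LSA} (b), $\dot f=v$ is constant, so $f(t)=\exp(tv)$. The functions $\chi_j(f(t))$ are both rational and exponential, which forces $v\in V_u$. Moreover $f$ meets $D$ only at $\infty$, and it does so transversally. This proves (a).

It follows that every $f\in\cH$ pulls $D$ back to a single reduced point of $\PP^1\setminus\{0\}$. The group of maps $t\mapsto t/(1+\beta t)$ acts simply transitively on $\PP^1\setminus\{0\}$ and does not change $\tau$. Hence $\cH\cong\cH^\infty\times\C$, where
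\[ \cH^\infty=\{f\in\cH : f(\infty)\in D\}. \]
So $\cH^\infty$ is smooth and irreducible. A dense subset of it consists of curves $\exp(tv)$, and by continuity every member has this form, with $v=\tau(f)\neq0$.

Thus $\tau:\cH^\infty\to V_u\setminus\{0\}$ is injective. It is an immersion, since the variation of $\exp(tv)$ is $t$ times the variation of $v$. It is proper by Lemma \ref{limit}. So it is a closed embedding with image $\cC\setminus\{0\}$, which proves (b) and (c).
\end{proof}

For toric manifolds $V_u=0$, and we recover the linearity of the VMRT, which was proved in \cite{CFH14}.

\section{Proof of the Main Theorem}

Assume now that $X$ has Picard number one. Then every component of $D$ is ample. There are rational curves through $o$, for instance the closures of one-dimensional subgroups of $G$. Choose one of least degree, and let $\cH$ be the component containing its normalization map. A limit of cycles from $\cH$ has a rational component through $o$, and this component already has the full degree. So $\cH$ is a minimal family. Since $-K_X\cdot f=p+2>0$, the divisor $-K_X$ is ample.

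\begin{lemma}\label{span}
The cone $\cC$ spans $V$.
\end{lemma}

\begin{proof}
Let $\ell\in V^*$ vanish on $\cC$. For $f\in\cM$ and $f(s)\in U$, the vector $\dot f(s)$ is the value of $\tau$ at a member of $\cH$. Hence $f^*\ell(\omega)=0$ for all $f\in\cM$. Write
\[ \ell(\omega)=dx+\sum_jc_j\,d\log\chi_j, \]
where $x$ is a linear combination of $x_1,\dots,x_k$.

If $x\neq0$, it has a pole along some $D_i$. A sufficiently general $f\in\cM$ meets the ample divisor $D_i$ at a point where $x\circ f$ has a pole. Then $f^*\ell(\omega)$ has a pole of order at least two, which is impossible. So $x=0$.

A general $f$ meets every $D_i$ transversally. Taking residues gives $\sum_jc_j\operatorname{ord}_{D_i}\chi_j=0$ for all $i$. The divisors of $\chi_1,\dots,\chi_r$ are linearly independent, because a character with zero divisor is trivial. Hence all $c_j$ vanish, and $\ell=0$.
\end{proof}

\begin{lemma}\label{linear}
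If $\cC$ is a linear subspace, then $X\cong\PP^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{span}, $p+1=\dim\cC=n$. So the least anticanonical degree of a rational curve through $o$ is $n+1$. By translation, the same holds at every point of $U$. Proposition \ref{CMS} now applies.
\end{proof}

\begin{proposition}\label{ring}
Suppose that $X\not\cong\PP^n$. Then $G$ is the vector group $V$, and for every $m\geq0$ the space $H^0(X,\cO(mD))$ equals
\[ R_m=\{h\in\C[V] : \partial_v^{\,m+1}h=0\ \text{ for all }v\in\cC\}. \]
Consequently $X\cong\Proj\bigoplus_{m\geq0}R_m$.
\end{proposition}

\begin{proof}
By Lemma \ref{linear}, $\cC$ is not linear. Theorem \ref{dichotomy} and Lemma \ref{span} give $V=V_u$ and $D\cdot f=1$. Since every component of $D$ is ample, $D$ is irreducible.

Up to reparametrization, the members of $\cM$ are the lines $x+tv$ with $x\in V$ and $v\in\cC\setminus\{0\}$. Each of them pulls $D$ back to $[\infty]$. Let $h\neq0$ be a polynomial with pole order $d$ along $D$. Then $h(x+tv)$ has degree at most $d$ in $t$ for all these lines. The degree equals $d$ for a sufficiently general line, since such a line avoids the intersection of $D$ with the closure of $\{h=0\}$. Therefore $d\leq m$ if and only if $h\in R_m$. The last assertion holds because $D$ is ample.
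\end{proof}

\begin{proof}[Proof of the Main Theorem]
Property (F1) is part of Proposition \ref{ring}. Property (F3) follows from Theorem \ref{dichotomy}, Lemma \ref{span} and Proposition \ref{ring}, since the spaces $R_m$ depend only on $\cC\subset V$.

For (F2), fix $x\in V$. The dilations with center $x$ preserve each $R_m$, so they extend to a $\C^*$-action on $X$. This action fixes $x$ and acts on $T_xX$ by scalars. If $mD$ is very ample, the action is linear in the embedding $X\subset\PP(R_m^*)$. Hence $X$ is Euler-symmetric in this embedding.

For (F4), let $G'$ be a second group as in the theorem, with dense orbit $U'$. Choose $o\in U\cap U'$, and use the same family $\cH$ for both groups. Both groups are vector groups, and evaluation at $o$ identifies both Lie algebras with $T_oX$. The cone $\cC\subset T_oX$ is defined by $\cH$ alone. So the isomorphism
\[ U\to U',\qquad \exp_G(a)\cdot o\mapsto\exp_{G'}(a)\cdot o\qquad(a\in T_oX) \]
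identifies the graded rings that Proposition \ref{ring} attaches to $G$ and to $G'$. It therefore extends to an automorphism of $X$, and this automorphism conjugates $G$ to $G'$.
\end{proof}

The smoothness of $X$ cannot be dropped: the weighted projective plane $\PP(1,1,2)$ is toric and has Picard number one, so (F1) fails for it. Proposition \ref{ring} reduces the classification of the varieties in the Main Theorem to deciding for which smooth projective varieties $\PP\cC$ the scheme $\Proj\bigoplus R_m$ is smooth and projective. We do not know the answer to this question. It would also be interesting to know whether Theorem \ref{dichotomy} has an analogue for noncommutative unipotent groups, where $\omega$ is no longer closed and nonabelian LSA's may be expected to appear.

\begin{thebibliography}{99}\small

\bibitem{Arz11} I. Arzhantsev, Flag varieties as equivariant compactifications of $\G_a^n$, Proc. Amer. Math. Soc. 139 (2011).

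\bibitem{AZ22} I. Arzhantsev and Yu. Zaitseva, Equivariant completions of affine spaces, Russian Math. Surveys 77 (2022).

\bibitem{BGT22} V. Borovik, S. Gaifullin and A. Trushin, Commutative actions on smooth projective quadrics, Comm. Algebra 50 (2022).

\bibitem{CD15} C. Casagrande and S. Druel, Locally unsplit families of rational curves of large anticanonical degree on Fano manifolds, Int. Math. Res. Not. (2015).

\bibitem{CFH14} Y. Chen, B. Fu and J.-M. Hwang, Minimal rational curves on complete toric manifolds and applications, Proc. Edinb. Math. Soc. 57 (2014).

\bibitem{CMS02} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron, Characterizations of projective space and applications to complex symplectic manifolds, Adv. Stud. Pure Math. 35 (2002).

\bibitem{CK05} Y. Choi and H. Kim, A characterization of Cayley hypersurface and Eastwood and Ezhov conjecture, arXiv:math/0503249.

\bibitem{Dev15} R. Devyatov, Unipotent commutative group actions on flag varieties and nilpotent multiplications, Transform. Groups 20 (2015).

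\bibitem{Fox17} D. J. F. Fox, Left-symmetric algebras and homogeneous improper affine spheres, arXiv:1707.08896.

\bibitem{FH14} B. Fu and J.-M. Hwang, Uniqueness of equivariant compactifications of $\C^n$ by a Fano manifold of Picard number 1, Math. Res. Lett. 21 (2014).

\bibitem{FH20} B. Fu and J.-M. Hwang, Euler-symmetric projective varieties, Algebr. Geom. 7 (2020).

\bibitem{FM19} B. Fu and P. Montero, Equivariant compactifications of vector groups with high index, C. R. Math. Acad. Sci. Paris 357 (2019).

\bibitem{HT99} B. Hassett and Yu. Tschinkel, Geometry of equivariant compactifications of $\G_a^n$, Int. Math. Res. Not. (1999).

\bibitem{HK15} J.-M. Hwang and H. Kim, Varieties of minimal rational tangents on Veronese double cones, Algebr. Geom. 2 (2015).

\bibitem{HL} J.-M. Hwang and Q. Li, Minimal rational curves on equivariant compactifications of symmetric spaces, preprint.

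\bibitem{HM01} J.-M. Hwang and N. Mok, Cartan--Fubini type extension of holomorphic maps for Fano manifolds of Picard number 1, J. Math. Pures Appl. 80 (2001).

\bibitem{KL84} F. Knop and H. Lange, Commutative algebraic groups and intersections of quadrics, Math. Ann. 267 (1984).

\bibitem{Kol96} J. Koll\'ar, Rational Curves on Algebraic Varieties, Springer, 1996.

\bibitem{Sha09} E. Sharoyko, Hassett--Tschinkel correspondence and automorphisms of the quadric, Sb. Math. 200 (2009).

\end{thebibliography}

\end{document}
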